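\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{On the rate of acceleration in Ulam's original model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Fermi acceleration in Ulam's piecewise linear model takes place on a logarithmic scale for all values of the parameters, resonant or not. The speed at time $t$ is $O(\log t)$ in probability. Along almost every orbit, the largest speed attained up to time $t$ lies between $(\log t)^{1-o(1)}$ and $(\log t)^{2+o(1)}$. The mean energy, by contrast, depends on the arithmetic of the ratio of the extreme wall distances: it grows like $t^{1+o(1)}$ for rational ratios, and at most like $t^{1/2+o(1)}$ for almost every ratio.
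\end{abstract}

\maketitle

\section{Introduction}

Fermi \cite{Fe} suggested in 1949 that cosmic rays owe their energy to repeated encounters with moving magnetic fields. To test this idea, Ulam \cite{Ul} studied in 1961 a particle bouncing between a fixed wall and a second wall, whose distance from the first oscillates linearly between two values $A<B$. He wanted to know whether the particle gains energy in the long run, and how fast.

For sufficiently smooth wall motions, KAM theory shows that every orbit has bounded energy \cite{LL,Pu}. For motions with a corner, De Simoi and Dolgopyat \cite{DD} derived a normal form at high energy and analyzed its hyperbolic and elliptic regimes. Ulam's own wall is parabolic, so neither analysis applies to it.

The works closest to ours are \cite{Zh} and \cite{DZ}. Zharnitsky \cite{Zh} found a null set of linearly escaping orbits for Ulam's parameters, where $B/A=2$. Dong and Zhou \cite{DZ} showed that the high-energy phase space is foliated by invariant lines. When $B/A$ is an integer, they reduced the dynamics on these lines to skew products over rotations and proved that almost every orbit is recurrent. They asked what happens without resonance, where each line carries a non-periodic exchange of infinitely many intervals. Neither paper gives a growth rate for typical orbits.

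In this paper we estimate that rate for all parameters. The speed is $O(\log t)$ in probability (Theorem \ref{thm:typ}). Almost every orbit satisfies
\[
c\,\frac{\log t}{\log\log t}\le \sup_{[0,t]}|v|\le(\log t)^2(\log\log t)^{1+\kappa}
\]
for every $\kappa>0$ and all large $t$ (Theorem \ref{thm:rec}). The mean energy grows essentially linearly when $B/A$ is rational, as a random walk model would predict, but this prediction fails for almost every ratio (Theorem \ref{thm:en}).

For sums over circle rotations, logarithmic laws go back to Khintchine \cite{Kh} and Kesten \cite{Ke}. When $B/A$ is irrational, no reduction to a rotation is available. Similarly slow spreading has been observed numerically in certain irrational polygonal billiards \cite{KH,WCP}.

As for the method, we identify the motion with the vertical flow on a folded strip. This surface is simply connected. We complexify the conserved quantity and uniformize the surface by the plane. The area theorem then bounds the distortion by a harmonic function whose mean is $O(\log t)$, uniformly in the arithmetic of $B/A$. The use of potential theory on Teichm\"uller discs to control deviations is due to Kontsevich and Forni, see \cite{EKZ,Fo}. The lower bound is elementary. It excludes near-connections between discontinuities, in the spirit of \cite{Bo,KMS,MW}.

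The plan is as follows. In \S\ref{sec:model} we derive an exact normal form and construct the folded strip. In \S\ref{sec:conf} we prove the conformal estimates, and in \S\ref{sec:rate} the three theorems. Open problems are discussed in \S\ref{sec:conc}.

\section{The Piecewise Linear Fermi-Ulam Model}\label{sec:model}

Fix $B>A>0$ and $T>0$. The distance $l(t)$ between the walls is continuous, $2T$-periodic, and affine on $[0,T]$ and $[T,2T]$, with $l(0)=B$ and $l(T)=A$. Collisions are elastic, and $v(t)$ denotes the velocity of the particle. We discard the null set of orbits that hit the moving wall at a time in $T\Z$. An \emph{ensemble} is a probability measure on the initial conditions with bounded density and compact support.

The goal of this section is to replace the mechanical system by a composition of two piecewise reflections of the line.

\subsection{The Exact Normal Form}

We double the space across the fixed wall. The particle then moves in $[-l(t),l(t)]$ with a velocity $V$ such that $|V|=|v|$. On reaching $\pm l(t)$ it jumps to $\mp l(t)$, and $V$ changes by $\mp2\dot l$. Let $(x_j,V_j)$ be its state at time $jT$.

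Put $a=2B$, $b=2A$ and $a_j=2l(jT)$, so that $a_j$ alternates between $a$ and $b$. For $\beta\in\R$ consider the recursion
\begin{equation}\label{eq:xi}
\xi_{j+1}=\xi_j-\beta-(2i_j+1)a_j,\qquad i_j=\lfloor \xi_j/a_j\rfloor .
\end{equation}
The parameter $\beta$ labels the invariant lines of \cite{DZ}. The following description is valid at all energies.

\begin{prop}[Exact normal form]
If the relations
\begin{equation}\label{eq:dict}
x_j=\xi_j-(i_j+\tfrac12)a_j,\qquad TV_j=-\beta+(i_j+\tfrac12)(a_{j+1}-a_j)
\end{equation}
hold for $j=0$, then they hold for all $j\ge0$. For $t\in[jT,(j+1)T]$, the velocity $V(t)$ lies between $V_j$ and $V_{j+1}$.
\end{prop}

\begin{proof}
On this time interval let $X(t)=x_j+V_j(t-jT)$, and let $m(t)$ be the integer nearest to $X(t)/(2l(t))$. Since $l$ is affine, the state at time $t$ is $(X-2ml,\,V_j-2m\dot l)$. The ratio $X/l$ is monotone, which gives the second claim.

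If \eqref{eq:dict} holds for $j$, then $x_j+TV_j=\xi_{j+1}+(i_j+\frac12)a_{j+1}$. At the end of the interval we therefore have $m=i_j+i_{j+1}+1$. Substituting this into $x_{j+1}=x_j+TV_j-ma_{j+1}$ and $TV_{j+1}=TV_j-m(a_{j+1}-a_j)$ gives \eqref{eq:dict} for $j+1$.
\end{proof}

Let $J=[0,a-b)$. For $j=0$, \eqref{eq:dict} is a bijection from $\{(\xi_0,\beta)\in\R\times J\}$ onto the doubled phase space. It has constant Jacobian, and $\beta$ depends only on $V_0$. Writing $u_n=\xi_{2n}$, we obtain
\begin{equation}\label{eq:speed}
C^{-1}|u_n|-C\le |v(t)|\le C|u_n|+C,\qquad 2nT\le t\le 2(n+1)T .
\end{equation}

Let $\sigma^+$ reflect each cell of the grid $a\Z$ in its midpoint, and let $\sigma^-_\beta$ do the same for the grid $b\Z-\beta$. By \eqref{eq:xi}, $\sigma^+u_n=-\xi_{2n+1}-\beta$ and
\[
u_{n+1}=S_\beta u_n,\qquad S_\beta=\sigma^-_\beta\circ\sigma^+ .
\]
Thus $S_\beta$ preserves Lebesgue measure and moves points by at most $a+b$. The map $(u,\beta)\mapsto(S_\beta u,\beta)$ commutes with the lattice $\Lambda$ generated by $(a,-a)$ and $(0,b)$. It preserves the normalized Lebesgue measure $\mu$ on $\R^2/\Lambda$, and $u_n-u_0$ is a function on this torus. Every ensemble projects to a measure bounded by a multiple of $\mu$.

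\subsection{The Folded Strip}

\begin{definition}[Folded strip]
Let $\tau=\beta+is$ with $s>0$. From the strip $\{-s\le\im z\le0\}$ remove the top grid $a\Z$ and the bottom grid $b\Z-\tau$. Glue each boundary cell to itself by the half-turn about its midpoint. The resulting Riemann surface is denoted by $X_\tau$.
\end{definition}

At a midpoint $z_0$ the local coordinate is $(z-z_0)^2$. The surface depends only on $\tau$ modulo $b$. A vertical line that reaches the top at $u$ continues downwards from $\sigma^+u$, and returns to the top at $S_\beta u$ after length $2s$.

We use the explicit coordinates
\[
\psi^+(z)=z-\frac{ia}{\pi}\Log\big(1-e^{-2\pi iz/a}\big),\qquad
\psi^-(z)=z+\frac{ib}{\pi}\Log\big(1-e^{2\pi i(z+\tau)/b}\big).
\]
Since $e^{2\pi i\psi^+/a}=-4\sin^2(\pi z/a)$, the map $\psi^+$ is a conformal bijection onto $\C$ of the half-plane $\{\im z\le0\}\setminus a\Z$ with its boundary cells folded. The same holds for $\psi^-$ on the folded half-plane above the bottom line. Moreover,
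\begin{equation}\label{eq:impsi}
\im\psi^+=-\frac a\pi\log\Big|2\sin\frac{\pi z}a\Big|,\qquad
\im\psi^-=-s+\frac b\pi\log\Big|2\sin\frac{\pi(z+\tau)}b\Big| .
\end{equation}
For real $u\notin a\Z$, the number $\re\psi^+(u)$ is the midpoint of the cell containing $u$.

\section{The Conformal Estimates}\label{sec:conf}

Throughout this section $a/b$ is rational, and $L>0$ is a common multiple of $a$ and $b$. We fix $p\in(0,1)$ and a large integer $n$. The constants $C$ may depend on $p$ and on a compact subset of $(0,\infty)$ containing $a$ and $b$. They \emph{never depend on $L$ or $n$}. This will allow us to pass to irrational ratios in \S\ref{sec:rate}.

We uniformize $X_\tau$ in \S\ref{ss:unif}, bound the distortion in \S\ref{ss:area} and \S\ref{ss:conj}, and relate it to orbits in \S\ref{ss:reg}.

\subsection{Uniformization}\label{ss:unif}

Put
\[
\eps=n^{-5},\qquad H=C_0\log n,\qquad U^\pm=\{\pm\im\psi^\pm>H-1\},
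\]
where $C_0$ is a large constant. We use \eqref{eq:impsi} and the bounds $|\sin z|\ge\frac2\pi\dist(z,\pi\Z)$ and $|\sin z|\ge\sinh|\im z|$. They show that $U^+$ lies within $\eps/4$ of the top grid. If $s\le H/2$, then $U^-$ lies within $\eps/4$ of the bottom grid, and otherwise $U^-\subset\{\im z<-1\}$. Hence for every $s>\eps/2$ the sets $U^\pm$ are disjoint subsets of $X_\tau$, and $U^-$ misses the top line.

The strip modulo $L$ is an annulus, and the gluing folds each of its boundary circles onto a tree. So $X_\tau/L\Z$ is a sphere with two points removed, and the coordinates $\psi^\pm$ show that these are conformal punctures. There is thus a conformal bijection
\[
w_\tau:X_\tau\to\C,\qquad w_\tau(z+L)=w_\tau(z)+L,
\]
unique up to an additive constant. The maps $f_\pm=w_\tau\circ(\psi^\pm)^{-1}$ are univalent on $\{\pm\im\zeta>H-1\}$, and
\[
f_\pm(\zeta)=\zeta+\sum_{j\ge0}\alpha_j^\pm e^{\pm2\pi ij\zeta/L}.
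\]
We normalize $w_\tau$ by $\alpha_0^+=0$. The domains $\Omega^\pm=f_\pm(\{\pm\im\zeta>H\})$ are disjoint.

\begin{lemma}[Holomorphic dependence]\label{lem:hol}
The quantities $f_\pm(\zeta)$, $\alpha_0^-$ and $w_\tau(u)$, for $u\in\R\setminus a\Z$, are holomorphic in $q=e^{2\pi i\tau/b}$, jointly with $\zeta$, on a neighborhood of the disc $\mathbb D=\{|q|\le e^{-2\pi\eps/b}\}$. At $q=0$,
\[
f_+(\zeta)=\zeta,\qquad f_-(\zeta)=\psi^+(\zeta),\qquad \alpha_0^-=0,\qquad w_\tau(u)=\psi^+(u).
\]
\end{lemma}

\begin{proof}
We use the Ahlfors--Bers theorem \cite{AB}: the solution of the Beltrami equation on the sphere that fixes $0,1,\infty$ depends holomorphically on the coefficient, and tends to the identity when the coefficient tends to $0$ in $L^\infty$.

Fix $\tau_0$, and a smooth function $\chi$ equal to $0$ near $0$ and to $1$ near $-\im\tau_0$. For $\tau$ near $\tau_0$, the map $z\mapsto z-(\tau-\tau_0)\chi(\im z)$ is a quasiconformal homeomorphism $X_{\tau_0}\to X_\tau$. It commutes with $L\Z$, and its Beltrami coefficient is holomorphic in $\tau$. It is the identity near the top, and shifts $\psi^-$ by $\tau_0-\tau$ near the bottom. Hence $w_\tau(u)$ is holomorphic in $\tau$, and $f_\pm$ are jointly holomorphic for large $|\im\zeta|$. By Hartogs' theorem they are so on their whole domains. All these functions are $b$-periodic in $\tau$.

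Now let $s\to\infty$ with $L$ fixed. In the band $|\im z+s/2|\le1$, both $\psi^\pm$ are exponentially $C^1$-close to the identity. Interpolating there between $\psi^+$ above and $\psi^-$ below gives a homeomorphism $\Psi_\tau:X_\tau\to\C$ that commutes with $L\Z$. Its Beltrami coefficient tends to $0$ and is supported in the band. After exponentiating and rescaling, $w_\tau\circ\Psi_\tau^{-1}$ becomes a map of the sphere that is conformal outside a fixed annulus. By the Ahlfors--Bers theorem and the maximum principle, the oscillation of $w_\tau-\Psi_\tau$ on $X_\tau$ tends to $0$. Our normalization then gives $w_\tau-\Psi_\tau\to0$ uniformly. This yields the stated limits, and $q=0$ is a removable singularity.
\end{proof}

\subsection{The Area Inequality}\label{ss:area}

For $x\in\R$ define
\begin{gather*}
e(x,\tau)=\int_H^\infty\big(|f_+'(x+iy)-1|^2+|f_-'(x-iy)-1|^2\big)\,dy,\\
\rho(x,\tau)=H+\sup_{r\ge H}\frac1{2r}\int_{x-r}^{x+r}e(x',\tau)\,dx' .
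\end{gather*}
The function $\rho$ is continuous on $\R\times\mathbb D$. Its logarithm is subharmonic in $q$, because it is built from squared moduli of holomorphic functions by sums, integrals and a supremum. We write $\langle\cdot\rangle$ for the average over $(x,\beta)\in[0,L)\times[0,b)$ at $\tau=\beta+i\eps$.

\begin{prop}[Area inequality]\label{prop:area}
We have $\langle e\rangle\le 2H$ and $\langle\rho^p\rangle\le CH^p$.
\end{prop}

\begin{proof}
We compute areas in $\C/L\Z$. As $Y\to\infty$, the region between the curves $f_\pm(\R\pm iY)$ has area $L(2Y-\im\alpha_0^-)+o(1)$. It contains the disjoint images of the bands $H<\pm\im\zeta<Y$. Since $f_\pm'-1$ has zero mean on horizontal lines, these images have areas $L(Y-H)+\iint|f_\pm'-1|^2$. Therefore
\[
\frac1L\int_0^Le(x,\tau)\,dx\le 2H-\im\alpha_0^-(\tau).
\]
By Lemma \ref{lem:hol}, the right side is harmonic in $q$ and equals $2H$ at $q=0$. This proves the first bound.

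The weak $(1,1)$ maximal inequality gives $\frac1L\int_0^L\rho^p\,dx\le C(H+\frac1L\int_0^Le\,dx)^p$. Averaging over $\beta$ and applying Jensen's inequality proves the second bound.
\end{proof}

The number $\rho$ is the scale above which $f_\pm$ look like translations near $x$. To make this precise, put
\[
m_x=f_+(x+2iH)-2iH,\qquad R(x,\tau)=\rho(x,\tau)+|f_-(x-2iH)-m_x| .
\]

\begin{lemma}[Local shape]\label{lem:shape}
Fix $\tau$ and $\eta\in(0,1)$, and write $\rho_x=\rho(x,\tau)$.
\begin{enumerate}
\item[(a)] If $\im\zeta\ge\max(2H,\eta|\zeta-x|)$, then
$|f_+(\zeta)-m_x-(\zeta-x)|\le C_\eta\sqrt{\rho_x|\zeta-x|}$.
\item[(b)] $|x-y|\le2|m_x-m_y|+C(\rho_x+\rho_y)$ for all real $x,y$.
\item[(c)] If $W\notin\Omega^+$, then $|W-m_x|\le C_\eta\rho_x$ or $\im(W-m_x)\le\eta|W-m_x|$.
\item[(d)] If $W\notin\Omega^+\cup\Omega^-$ and $\re(W-m_x)=0$, then $|W-m_x|\le CR(x,\tau)$.
\end{enumerate}
\end{lemma}

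\begin{proof}
(a) The mean value inequality on the disc of radius $\frac12\im\zeta$ about $\zeta$ gives $|f_+'(\zeta)-1|^2\le C_\eta\rho_x/\im\zeta$ throughout the stated region. This region is convex, and we integrate along the segment from $x+2iH$ to $\zeta$.

(b) Apply (a), for both $x$ and $y$, at $\zeta=x+i(|x-y|+2H)$. This gives
\[
|m_x-m_y-(x-y)|\le C\sqrt{(\rho_x+\rho_y)(|x-y|+H)}\le\tfrac12|x-y|+C(\rho_x+\rho_y).
\]

(c) Let $D=|W-m_x|$. Suppose that $\im(W-m_x)>\eta D$ and that $D/\rho_x$ is large. On the disc of radius $\eta D/2$ about $x+W-m_x$, part (a) applies with $\eta/4$, and its error term is smaller than this radius. By Rouch\'e's theorem, $f_+$ takes the value $W$ in the disc.

(d) Let $m_x^-=f_-(x-2iH)+2iH$. Part (c) with $\eta=\frac14$, and its mirror image for $f_-$, give
\[
\im(W-m_x)\le\tfrac14|W-m_x|+C\rho_x,\qquad -\im(W-m^-_x)\le\tfrac14|W-m^-_x|+C\rho_x .
\]
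Since $|m_x-m_x^-|\le3R$, we get $|\im(W-m_x)|\le\frac14|W-m_x|+CR$, and (d) follows.
\end{proof}

\subsection{A Conjugate Function Inequality}\label{ss:conj}

Lemma \ref{lem:shape}(c) confines $W$ from one side only. Holomorphy in $q$ turns this into a bound on $|W-m_x|$, through the following variant of Kolmogorov's theorem on conjugate functions (see \cite{Du} for the classical form).

\begin{lemma}[Omitted sector]\label{lem:sector}
There are $\eta,C>0$, depending only on $p$, with the following property. Let $G$ be holomorphic near the closed unit disc, and let $\rho>0$ be continuous on that disc with $\log\rho$ subharmonic. Suppose that at each point $|G|\le\rho$ or $\im G\le\eta|G|$. Then the means over the unit circle satisfy
\[
\int|G|^p\le C\Big(|G(0)|^p+\int\rho^p\Big).
\]
\end{lemma}

\begin{proof}
Choose $\eta$ with $p(\frac\pi2+\arcsin\eta)<\frac\pi2$. Wherever $\im G\le\eta|G|$, the principal power satisfies $\re(iG)^p\ge c|G|^p$ with $c>0$.

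Let $O$ be the outer function with $|O|=\rho$ on the circle. It has no zeros, and $\rho\le|O|$ in the disc. Put $Q=G/O$. Take a smooth $\theta$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$, and set
\[
\Phi=\theta(|Q|)\re(iG)^p,\qquad \Theta=|O|^p(1+|Q|^2)^{p/4}.
\]
The function $\Phi$ is smooth and nonnegative, and it is harmonic outside the set $\{2\le|Q|\le3\}$. Near a point of that set it is the real part of $O^p$ times a smooth function of $Q$. Hence on that set
\[
|\Delta\Phi|\le C|O|^p\big(|Q'|^2+|O'/O|^2\big).
\]
On the other hand, $\Delta\Theta=\Theta\,(\Delta\log\Theta+|\nabla\log\Theta|^2)$, where
\[
\Delta\log\Theta=\frac{p|Q'|^2}{(1+|Q|^2)^2},\qquad |\nabla\log\Theta|\ge p|O'/O|-|Q'| .
\]
So $\Delta\Theta\ge0$ everywhere, and $\Delta\Theta\ge c'|O|^p(|Q'|^2+|O'/O|^2)$ where $|Q|\le3$.

It follows that $\Phi-C\Theta$ is superharmonic for a large constant $C$. On each circle about $0$ we thus have $\int\Phi\le|G(0)|^p+C\int\Theta$. Finally, $\Phi\ge c|G|^p-C'|O|^p$ and $C\Theta\le\frac c2|G|^p+C'|O|^p$. Letting the radius tend to $1$ completes the proof.
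\end{proof}

Define
\[
R^*(x,\beta)=\sup_{s\ge\eps}R(x,\beta+is),\qquad g(x,\beta)=\big(\rho(x,\tau)+|w_\tau(x)-m_x|\big)\big|_{\tau=\beta+i\eps}.
\]
If $\dist(x,a\Z)<\eps$, we set $g=0$ instead.

\begin{prop}[Logarithmic distortion]\label{prop:mom}
We have $\langle g^p\rangle+\langle (R^*)^p\rangle\le C(\log n)^p$.
\end{prop}

\begin{proof}
Fix $x$. Let $W$ be either $f_-(x-2iH)$ or, when $\dist(x,a\Z)\ge\eps$, the point $w_\tau(x)$. In both cases $W\notin\Omega^+$ for all $s\ge\eps$. By Lemma \ref{lem:hol}, $G=W-m_x$ is holomorphic near $\mathbb D$ and $|G(0)|\le CH$. By Lemma \ref{lem:shape}(c), we may apply Lemma \ref{lem:sector} with $C_\eta\rho$ in place of $\rho$. Averaging over $x$ and using Proposition \ref{prop:area} gives $\langle g^p\rangle+\langle R^p\rangle\le CH^p$.

The function $R^{p/2}$ is subharmonic on $\mathbb D$, and vertical lines in $\tau$ are radii in $q$. The radial maximal function of a Poisson integral is bounded on $L^2$ \cite{Du}. Hence $\langle(R^*)^p\rangle\le C\langle R^p\rangle$.
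\end{proof}

\subsection{Regular Orbits}\label{ss:reg}

\begin{definition}[Regular orbits]
A point $(u_0,\beta)$ is \emph{regular} if $\dist(\xi_j,a_j\Z)>5n\eps$ for all $|j|\le4n$.
\end{definition}

This definition makes sense for any ratio $a/b$. Each $\xi_j$ is uniformly distributed modulo $a_j$ under $\mu$, so
\begin{equation}\label{eq:irreg}
\mu\{\text{not regular}\}\le Cn^{-3}.
\end{equation}

For a regular point and $\tau=\beta+i\eps$, let $I\subset X_\tau$ be the vertical trajectory from $u_0$ to $u_n$. It has length $2n\eps$. Unfolding along the trajectory gives a holomorphic map from the disc of radius $4n\eps$ into $X_\tau$, which sends $0$ to $u_0$ and $[0,2n\eps i]$ onto $I$. The map need not be injective, and it may branch over the midpoints of cells. By regularity, its image stays at horizontal distance greater than $n\eps$ from both grids. In particular it avoids $U^+\cup U^-$.

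\begin{lemma}[Propagation]\label{lem:prop}
For every $\lambda$ there is $\lambda'$, independent of $L$ and $n$, such that the following hold.
\begin{enumerate}
\item[(a)] Let $(u_0,\beta)$ be regular, $\tau=\beta+i\eps$ and $M\ge\rho(x,\tau)$. If $|w_\tau-m_x|\le\lambda M$ at one point of $I$, then $|w_\tau-m_x|\le\lambda'M$ on all of $I$.
\item[(b)] Let $u\in\R$ with $\dist(u,a\Z)\ge\eps$, and let $M\ge R^*(x,\beta)$ and $\eps\le s'\le s\le2s'$. If $|w_\tau(u)-m_x|\le\lambda M$ at $\tau=\beta+is$, then $|w_\tau(u)-m_x|\le\lambda'M$ at $\tau=\beta+is'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:shape}(a) there is a constant $K$ such that, whenever $M\ge\rho(x,\tau)$, the points $P_1=f_+(x+2iH)$ and $P_2=f_+(x+iKM)$ satisfy
\begin{equation}\label{eq:two}
M\le|P_2-P_1|\le2KM,\qquad |P_1-m_x|\le2M .
\end{equation}
The function $(w_\tau-P_1)/(P_2-P_1)$ omits $0$ and $1$ outside $U^+$. By Schottky's theorem, the modulus of a holomorphic function omitting $0$ and $1$ on a disc is bounded in terms of its modulus at one point and the hyperbolic distance to that point. For (a), apply this on the unfolding disc. For (b), apply it in the variable $\tau$ on the half-plane $\{s>\eps/2\}$.
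\end{proof}

\section{The Rate of Acceleration}\label{sec:rate}

We now return to arbitrary parameters $B>A>0$ and $T>0$. We treat the typical speed in \S\ref{ss:typ}, the record speed in \S\ref{ss:rec}, and the mean energy in \S\ref{ss:en}.

Two reductions apply to Propositions \ref{prop:disp} and \ref{prop:bar} below. First, the events there are empty unless $N\le(a+b)n$. We may therefore assume this inequality, take $n$ large, and absorb \eqref{eq:irreg} into the bounds.

Second, we may assume that $a/b$ is rational. Indeed, each event is defined by strict inequalities on a finite orbit segment that avoids the grids. Such a segment depends continuously on $b$. So a point that belongs to the event for $b$ also belongs to it for all nearby $b'$. Since the constants do not depend on $L$, Fatou's lemma transfers the bounds from rational $a/b'$ to $a/b$.

\subsection{The Typical Speed}\label{ss:typ}

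\begin{prop}[Displacement]\label{prop:disp}
For $p,\delta\in(0,1)$, $n\ge2$ and $N>0$,
\begin{gather*}
\mu\{|u_n-u_0|>N\}\le C(\log n/N)^p,\\
\mu\big\{\exists\,m\le n:\ \#\{1\le k\le m:|u_k-u_0|>N\}>\delta m\big\}\le C\delta^{-1}(\log n/N)^p .
\end{gather*}
\end{prop}

\begin{proof}
Let $(u_0,\beta)$ be regular, $k\le n$ and $\tau=\beta+i\eps$. Lemma \ref{lem:prop}(a), with $x=u_0$ and $M=g(u_0,\beta)$, gives $|w_\tau(u_k)-m_{u_0}|\le Cg(u_0,\beta)$. By definition, $|w_\tau(u_k)-m_{u_k}|\le g(u_k,\beta)$. Lemma \ref{lem:shape}(b) now yields
\[
|u_k-u_0|\le C\big(g(u_0,\beta)+g(u_k,\beta)\big).
\]
So $|u_k-u_0|>N$ forces $(u_0,\beta)$ or $(u_k,\beta)$ into the set $\{g>N/(2C)\}$. By Proposition \ref{prop:mom}, this set has normalized measure $O((\log n/N)^p)$ in $\R/L\Z\times\R/b\Z$. The dynamics preserves this measure, which projects to $\mu$. The first bound follows at once, and the second follows from the maximal ergodic inequality for the indicator of the same set.
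\end{proof}

\begin{thm}[Typical speed]\label{thm:typ}
For all parameters, every ensemble $\mathbb P$ and every $p\in(0,1)$, there is $C$ such that
\[
\mathbb P\big(|v(t)|>\lambda\log t\big)\le C\lambda^{-p}\qquad(t\ge2,\ \lambda\ge1).
\]
Moreover, for almost every orbit and every $\kappa>0$, we have $|v(t)|\le\log t\,(\log\log t)^{1+\kappa}$ outside a set of times of density zero.
\end{thm}

\begin{proof}
The first claim follows from \eqref{eq:speed} and Proposition \ref{prop:disp}.

For the second, take $n_j=\lceil\exp2^j\rceil$, $N_j=2^jj^{1+\kappa/2}$ and $\delta_j=j^{-\kappa/4}$. For $p$ close to $1$, the second bound of Proposition \ref{prop:disp} is summable in $j$. Hence almost surely, for large $j$ and $n_{j-1}<m\le n_j$, we have $|u_k-u_0|\le N_j$ for all but $\delta_jm$ indices $k\le m$. Finally, $N_j=o(\log k\,(\log\log k)^{1+\kappa})$ uniformly for $\sqrt m\le k\le m$.
\end{proof}

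\subsection{The Record Speed}\label{ss:rec}

\subsubsection{Barriers}

We first show that most intervals much longer than $(\log n)^2$ are crossed by no regular orbit in $n$ steps. Let $\mathcal C_n(N)$ be the set of $(x,\beta)$ for which there are a regular point $(u_0,\beta)$ and $k\le n$ such that $[x,x+N]$ lies strictly between $u_0$ and $u_k$. This set is $\Lambda$-invariant.

\begin{prop}[Barriers]\label{prop:bar}
For $p\in(0,1)$, $n\ge2$ and $N>0$, we have $\mu(\mathcal C_n(N))\le C\big((\log n)^2/N\big)^p$.
\end{prop}

\begin{proof}
Let $(x,\beta)\in\mathcal C_n(N)$, and let $u'<u''$ be the two points $u_0,u_k$. Given $M\le N$, call $y$ \emph{good} if $R^*(y,\beta)\le M$. We claim that the good points of $[x,x+N]$ have measure at most $C_1M\log n$. We may assume $M\ge H$, since otherwise there are no good points. It then suffices to consider good $y\in[x+a,x+N-a]$.

For each such $y$ there are $u\in\{u',u''\}$ and $s\ge\eps$ with
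\begin{equation}\label{eq:meet}
|w_\tau(u)-m_y|\le CM\quad\text{at }\tau=\beta+is .
\end{equation}
Indeed, for large $s$, Lemma \ref{lem:hol} gives $\re(w_\tau(u')-m_y)<0<\re(w_\tau(u'')-m_y)$. If one of these real parts vanishes for some $s\ge\eps$, then Lemma \ref{lem:shape}(d) gives \eqref{eq:meet}. Otherwise they still have opposite signs at $s=\eps$, so $\re(w_\tau-m_y)$ vanishes at a point of the trajectory $I$. Then Lemmas \ref{lem:shape}(d) and \ref{lem:prop}(a) give \eqref{eq:meet} with $s=\eps$.

Suppose that $s\ge n^2$ in \eqref{eq:meet}. By \eqref{eq:impsi}, $f_+=w_\tau\circ(\psi^+)^{-1}$ is then defined and univalent on $\{\im\zeta>-s/2\}$. The points $\psi^+(u)$, $y+2iH$ and $y+iKM$ lie within $Cn$ of $y$. By Koebe's distortion theorem, $f_+$ multiplies their mutual distances by comparable factors. Comparing \eqref{eq:two} with \eqref{eq:meet}, we get $|\psi^+(u)-y-2iH|\le CM$. Hence $|y-u|\le CM$.

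Suppose that $s<n^2$. By Lemma \ref{lem:prop}(b) we may enlarge $C$ and assume $s=2^j\eps$ for an integer $j\ge0$. There are $O(\log n)$ such pairs $(u,s)$. By Lemma \ref{lem:shape}(b), the good points satisfying \eqref{eq:meet} for a given pair form a set of diameter at most $CM$. This proves the claim.

Take $M=N/(2C_1\log n)$. Then at least half of $[x,x+N]$ is not good. By Fubini's theorem and Proposition \ref{prop:mom},
\[
\mu(\mathcal C_n(N))\le2\langle\mathbf 1_{R^*>M}\rangle\le C(\log n/M)^p.\qedhere
\]
\end{proof}

\subsubsection{Escape from Bounded Windows}

For the lower bound we work directly with \eqref{eq:xi}. It defines a bijection $F=F_\beta$ of two copies of $\R$, one for each parity of $j$. Let $\Gamma$ consist of $a\Z$ in the even copy and $b\Z$ in the odd copy. Then $F$ exchanges the copies, is a translation on each cell of $\Gamma$ (closed on the left), and satisfies $F_\beta=F_0-\beta$. Points in different copies are at infinite distance.

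\begin{prop}[Exit time]\label{prop:exit}
There is $c_1>0$ with the following property for all integers $N\ge1$ and $n\ge2$. The set of $\beta\in J$ for which some orbit segment $\xi_0,\dots,\xi_n$ stays in $[-N,N]$ has measure at most $CN^3(\log n)\,n^{-c_1/N}$.
\end{prop}

\begin{proof}
Put $D=n^{c_1/N}$. We may assume that $D\ge100$ and that $n$ is large, so $N=O(\log n)$. Suppose that such a segment exists.

\emph{Step 1: an empty range of scales.} Let $\xi_k,\xi_{k'}$, with $k<k'$, be a closest pair of terms, chosen with $k'-k$ minimal. Their distance satisfies $r_0\le CN/n\le n^{-1/2}$. Let $Y=\{\xi_k,\dots,\xi_{k'-1}\}$, and let $\pi$ be the cyclic permutation of $Y$ that agrees with $F$ except at $\xi_{k'-1}$. The set $F(Y)$ arises from $Y$ by moving one point by $r_0$, without changing the order.

For $z\in Y$, let $\gamma(z)\in(0,\infty]$ be the distance to the next point of $Y$ on the right. Let $d(z)>0$ be the distance to the next point of $\Gamma$ on the right. Since $F$ is injective and translates $[z,z+d(z))$,
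\begin{equation}\label{eq:gap}
\big|\min(\gamma(\pi z),d(z))-\min(\gamma(z),d(z))\big|\le r_0 .
\end{equation}
For the same reason, $\gamma(z)<d(z)$ implies $\gamma(\pi z)=\gamma(z)$, with at most two exceptions.

Only $O(N)$ points $z$ satisfy $d(z)\le\gamma(z)$, because each has its own point of $\Gamma$ in $(z,z+\gamma(z)]$. So $\gamma$ changes $O(N)$ times along the cycle. The values of $\gamma$, together with the values of $d$ at those $O(N)$ points, therefore form a set of at most $C_2N$ numbers, for an integer constant $C_2$. Take $c_1=1/(8C_2)$. For some $0\le i\le C_2N$, the interval
\[
(r,h],\qquad r=D^in^{-1/2},\quad h=Dr\le n^{-1/4},
\]
contains none of these numbers.

The set $Z=\{\gamma>r\}=\{\gamma>h\}$ is nonempty and $h$-separated. By the choice of $r$ and by \eqref{eq:gap}:
\begin{enumerate}
\item[(1)] if $z\in Z$, then either $d(z)\le r$, or else $d(z)>h$ and $\pi z\in Z$;
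\item[(2)] if $\pi z\in Z$ and $d(z)>2r$, then $z\in Z$.
\end{enumerate}

\emph{Step 2: a near-connection.} We claim that there are $y,y'\in\Gamma\pm h/2$ of modulus $O(N)$, and $1\le j\le n$, such that
\begin{enumerate}
\item[(i)] $\dist(F^iy,\Gamma)\ge h/4$ for $0\le i<j$;
\item[(ii)] the points $F^iy$, $1\le i\le j$, are $h/2$-separated;
\item[(iii)] $|F^jy-y'|\le4r$.
\end{enumerate}

Suppose first that some point of $Z$ has $d\le r$. Follow $\pi$ backwards from it to the first earlier point $z_0$ with $d(z_0)\le2r$. Write $z_i=\pi^iz_0$, so that the starting point is $z_j$ with $1\le j\le|Y|$. By (2) and (1), $z_1,\dots,z_j$ are distinct points of $Z$, and $d(z_i)>h$ for $1\le i<j$. Let $a'\in\{a,b\}$ be the length of the cell of $z_0$, and put
\[
y=z_0+d(z_0)-2a'+h/2,\qquad y'=z_j+d(z_j)+h/2 .
\]
The point $y$ lies one cell to the left of $z_0$, so \eqref{eq:xi} gives $Fy=Fz_0+d(z_0)+h/2$. The maps $F$ and $\pi$ differ at most once along $z_0,\dots,z_{j-1}$. By induction, $|F^iy-z_i-h/2|\le3r$ for $1\le i\le j$. This gives (i)--(iii).

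Otherwise (1) shows that $Z=Y$ and $d>h$ on $Y$. Let $z_0$ minimize $d$, and take $y=y'=z_0+d(z_0)-h/2$ and $j=|Y|$. By induction, $F^iy$ is within $r_0$ of $\pi^iz_0+d(z_0)-h/2$ for $i\le j$. Again (i)--(iii) hold.

\emph{Step 3: near-connections are rare.} Fix $r$, $y$, $y'$ and a power of two $\ell\le n$. Suppose that $\beta$ and $\beta'$ satisfy (i)--(iii) with lengths $\ell\le j\le j'<2\ell$, and that $|\beta-\beta'|\le h/(20\ell)$. By (i) for $\beta$,
\[
F_{\beta'}^iy=F_\beta^iy-i(\beta'-\beta)\qquad(0\le i\le j).
\]
By (iii), the points $F^j_{\beta'}y$ and $F^{j'}_{\beta'}y$ are then within $8r+h/10<h/2$ of each other. Condition (ii) for $\beta'$ forces $j=j'$, and then (iii) gives $|\beta-\beta'|\le8r/\ell$.

So in each interval of length $h/(20\ell)$, these parameters form a set of diameter at most $8r/\ell$. Their total measure in $J$ is at most $Cr/h=C/D$. There are $O(N^3\log n)$ choices of $(r,y,y',\ell)$, and the proposition follows.
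\end{proof}

\begin{thm}[Record speed]\label{thm:rec}
For all parameters there is $c>0$ such that almost every orbit satisfies, for every $\kappa>0$ and all large $t$,
\[
c\,\frac{\log t}{\log\log t}\le\sup_{[0,t]}|v|\le(\log t)^2(\log\log t)^{1+\kappa}.
\]
For almost every initial velocity, the lower bound holds for every initial position whose orbit is defined.
\end{thm}

\begin{proof}
If a regular orbit has $|u_k-u_0|>2N$ for some $k\le n$, then $(u_0+N/2,\beta)$ or $(u_0-3N/2,\beta)$ lies in $\mathcal C_n(N)$. By Proposition \ref{prop:bar} and \eqref{eq:irreg},
\[
\mu\Big\{\max_{k\le n}|u_k-u_0|>2N\Big\}\le C\big((\log n)^2/N\big)^p .
\]
For $n=\lceil\exp2^j\rceil$, $N=4^jj^{1+\kappa/2}$ and $p$ close to $1$, this is summable in $j$. The upper bound follows from the Borel--Cantelli lemma and \eqref{eq:speed}.

For the lower bound, take $n=2^j$ and $N=\lfloor c_1\log n/(6\log\log n)\rfloor$ in Proposition \ref{prop:exit}. The exceptional sets have measure $O(j^{-2})$. So for almost every $\beta$ and all large $j$, every orbit leaves $[-N,N]$ within $n$ half-periods. Now use \eqref{eq:speed} and the fact that $\beta$ depends only on the initial velocity.
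\end{proof}

\subsection{The Mean Energy}\label{ss:en}

The mean energy $E(t)=\frac12\int v(t)^2\,d\mathbb P$ is sensitive to rare fast orbits, and here arithmetic matters. A number $\alpha$ is of \emph{Roth type} if for every $\kappa>0$ there is $c>0$ with $\dist(j\alpha,\Z)\ge cj^{-1-\kappa}$ for all $j\ge1$. Almost every number, and every algebraic irrational, is of Roth type.

\begin{thm}[Mean energy]\label{thm:en}
Let $\mathbb P$ be an ensemble and $\kappa>0$. The following hold for all large $t$.
\begin{enumerate}
\item[(a)] For all parameters, $E(t)\le t^{1+\kappa}$.
\item[(b)] If $B/A$ is rational, and $\mathbb P$ is uniform on $\{|v|\le v_*\}$ with $v_*$ large enough, then $E(t)\ge ct$ for some $c>0$.
\item[(c)] If $B/A$ is of Roth type, then $E(t)\le t^{1/2+\kappa}$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Since $|u_n-u_0|\le(a+b)n$, Proposition \ref{prop:disp} gives $\int|u_n-u_0|^2\,d\mu\le Cn^{2-p}\log n$. Take $p$ close to $1$.

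(b) We use the multi-twist construction of Thurston and Veech \cite{Ve}. Let $a\Z+b\Z=d\Z$ with $d>0$, and let $L$ be a common multiple of $a$ and $b$. The vertical lines through $\frac d2\Z$ cut $X_i/L\Z$ into cylinders of width $d/2$ and integer circumferences. Choose $\nu>0$ such that $\nu d/2$ is a common multiple of these circumferences. The shear $(x,y)\mapsto(x,y+\nu x)$, applied in each cylinder, fixes its boundary. It therefore defines an affine homeomorphism of the surface that fixes both punctures.

This homeomorphism carries the circle $\im z=-\frac12$ to a closed line of slope $\nu$ that separates the punctures. A horizontal shear makes the line vertical in $X_{\beta_0+i}/L\Z$, where $\beta_0=-1/\nu$. We obtain an orbit of $S_{\beta_0}$ with $u_m=u_0\pm L$ for some $m$, which stays at a distance $d_0>0$ from the grids.

If $u_0$ changes by less than $d_0/2$ and $\beta_0$ by less than $d_0/(4n)$, the itinerary is unchanged for $n$ periods. So $|u_n-u_0|\ge cn$ on a set of $\mu$-measure at least $c/n$. Since $|J|\ge d$, the set $[0,L)\times J$ covers $\R^2/\Lambda$. For large $v_*$ the ensemble therefore dominates a positive multiple of $\mu$, and (b) follows from \eqref{eq:speed}.

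(c) By the Roth condition, every long interval $[x,x+N]$ contains a point $y\in a\Z$ within $\omega=CN^{\kappa-1}$ of $b\Z-\beta$. The reflection $\sigma^+$ moves no point across $y$, and $\sigma_\beta^-$ moves a set of measure at most $2\omega$ across it. So the points whose orbits cross $y$ within $n$ steps have measure at most $2n\omega$.

Let $\mathcal Y$ be the set of regular points with $u_n-u_0>2N$. An orbit that starts in $\mathcal Y$ with $u_0\in(x-N,x)$ crosses all of $[x,x+N]$. Hence
\[
\int_{x-N}^x\mathbf 1_{\mathcal Y}(u,\beta)\,du\le\mathbf 1_{\mathcal C_n(N)}(x,\beta)\,\min(N,2n\omega).
\]
Integrating over the torus and using Proposition \ref{prop:bar}, we obtain
\[
\mu(\mathcal Y)\le C(\log n)^2N^{-p}\min(1,nN^{\kappa-2}).
\]
Negative displacements are treated in the same way. Multiply by $N^2$ and sum over dyadic $N$, splitting the sum at $N=\sqrt n$. By \eqref{eq:irreg}, the irregular points contribute $O(1)$. For $\kappa<p$ this gives
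\[
\int|u_n-u_0|^2\,d\mu\le C(\log n)^2\,n^{1+(\kappa-p)/2}.
\]
Taking $p$ close to $1$ proves (c).
\end{proof}

\section{Concluding remarks}\label{sec:conc}

We have shown that the typical particle in Ulam's model reaches arbitrarily high speeds, but only at a polylogarithmic rate, whatever the parameters. The set constructed in the proof of Theorem \ref{thm:en}(b) also shows that the tail exponent in Theorem \ref{thm:typ} cannot exceed $1$ for rational ratios.

Several questions remain open. Theorem \ref{thm:rec} places the power of $\log t$ between $1$ and $2$ without determining it. We have not proved a lower bound for the speed at a given time, and it would be interesting to know whether $|v(t)|/\log t$ has a limit law, as in Kesten's theorem \cite{Ke}. We also do not know whether the exponent $1/2$ in Theorem \ref{thm:en}(c) is sharp.

Finally, the reduction to two reflections uses the fact that Ulam's wall advances and retreats at the same speed. This is what makes the invariant surfaces planar, and our argument does not apply to asymmetric sawtooth motions. Whether typical orbits of those models accelerate like a power of $t$ is a natural next question.

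\end{document}
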